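\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\calK}{\mathcal K}

\begin{document}

\title{On the sharp regularity threshold for bi-rotational Euler flows in $\bbR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the H\"older threshold for global regularity of swirl-free bi-rotational Euler flows in $\bbR^4$. Every finite-energy initial velocity in $C^{1,\alpha}$ with $\alpha\ge1/3$, and every initial velocity in $H^k$ with $k>3$, generates a global solution. No further condition is needed near the axes or at infinity. For each $\alpha<1/3$ we construct a finite-energy $C^{1,\alpha}$ flow, with nonnegative and compactly supported scalar vorticity, which blows up in finite time. We also prove global well-posedness for bounded vorticity under a scale-invariant Lorentz condition. In particular, all the local Yudovich-type solutions of Choi, Jeong and Lim are global.
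\end{abstract}

\section{Introduction}

This paper concerns the incompressible Euler equations in $\bbR^4$,
\begin{equation}\label{eq:euler}
\rd_tu+(u\cdot\nb)u+\nb p=0,\qquad \nb\cdot u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
Choi, Jeong and Lim \cite{CJL} proved that swirl-free bi-rotational solutions are global if the vorticity vanishes linearly on both axes and decays fast enough at infinity. Our goal is to remove these assumptions and to find the exact regularity at which global existence fails.

\subsection{The system for bi-rotational flows without swirl}

Write $\bx=(r\cos\theta,r\sin\theta,s\cos\phi,s\sin\phi)\in\bbR^4$, and put
\[
x=(r,s)\in\Pi:=(0,\infty)^2,\qquad \rho(x):=\min\{r,s\},\qquad d\mu:=rs\,dx .
\]
A vector field is \emph{bi-rotational without swirl} if $u=u^r(r,s)e^r+u^s(r,s)e^s$, where $e^r=\nb r$ and $e^s=\nb s$. Equivalently, $u$ is $O(2)\times O(2)$-equivariant. We call such a field \emph{admissible} if it is also divergence free. Its vorticity $\omega_{ij}=\rd_iu_j-\rd_ju_i$ is the two-form $\omega=w\,dr\wedge ds$ with $w=\rd_ru^s-\rd_su^r$, and \eqref{eq:euler} reduces to
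\begin{equation}\label{eq:q}
(\rd_t+u^r\rd_r+u^s\rd_s)\,q=0,\qquad q:=\frac{w}{rs}.
\end{equation}
The flow $X(t,\cdot)$ of $(u^r,u^s)$ maps $\Pi$ onto itself and preserves $\mu$. Hence all Lorentz norms of $q$ are conserved.

\subsection{Main results}

In \cite[Theorem 1.1]{CJL}, a local solution is constructed when
\begin{equation}\label{eq:CJLloc}
w_0\in L^\infty(\bbR^4),\qquad (1+r)(1+s)q_0\in L^{4,1}(\bbR^4).
\end{equation}
The main result there \cite[Theorem 1.3]{CJL} says that this solution is global if, in addition,
\begin{equation}\label{eq:CJLglob}
(1+r+s)q_0\in L^\infty(\bbR^4),\qquad (1+r^2+s^2)q_0\in L^1(\bbR^4).
\end{equation}
This covers $u_0\in H^k$ with $k>5$ and some extra decay. Egamberganov and Lim \cite{EL} improved the growth bound for finite-energy data, still assuming \eqref{eq:CJLglob}. Our first theorem dispenses with both conditions.

\begin{thm}\label{thm:global}
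Let $u_0$ be admissible, and assume that either
\[
u_0\in (C^{1,\alpha}\cap L^2)(\bbR^4)\ \text{ with }\ \tfrac13\le\alpha<1,\qquad\text{or}\qquad u_0\in H^k(\bbR^4)\ \text{ with }\ k>3 .
\]
Then the solution of \eqref{eq:euler} is global and remains in the same space. More generally, this holds for admissible $u_0\in C^{1,\beta}\cap L^2$ with any $\beta\in(0,1)$, provided that
\begin{equation}\label{eq:third}
|w_0(x)|\le C\Big(\frac{\rho(x)}{\min\{1,|x|\}}\Big)^{1/3}.
\end{equation}
\end{thm}

The range $k>3$ is the whole range of the classical local theory in $H^k(\bbR^4)$. The second theorem shows that the H\"older range is optimal.

\begin{thm}\label{thm:blowup}
For every $\alpha\in(0,\frac13)$ there is an admissible $u_0\in (C^{1,\alpha}\cap L^2)(\bbR^4)$, with $w_0$ nonnegative and compactly supported, whose solution has a finite lifespan $T$. Moreover, $\nrm{w(t)}_{L^\infty}\ge(T-t)^{-1}$ for $0\le t<T$.
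\end{thm}

Thus \emph{all admissible data in $C^{1,\alpha}\cap L^2$ give global solutions if and only if $\alpha\ge\frac13$}. Next we turn to bounded vorticity, where the energy may be infinite. Yudovich-type solutions are defined in Section \ref{subsec:yud}.

\begin{thm}\label{thm:yud}
Let $u_0$ be given by the Biot--Savart law from $w_0\in(L^{4,1}\cap L^\infty)(\bbR^4)$, and assume that
\[
N:=\nrm{q_0}_{L^{2,1}(\bbR^4)}+\big\||x|^{2/3}q_0\big\|_{L^{3,1}(\bbR^4)}<\infty .
\]
Then \eqref{eq:euler} has a unique global Yudovich-type solution, and $\nrm{w(t)}_{L^\infty}\le\nrm{w_0}_{L^\infty}\exp(e^{CNt})$ with an absolute constant $C$. The hypotheses follow from \eqref{eq:CJLloc}, and in that case the norms in \eqref{eq:CJLloc} remain bounded on bounded time intervals.
\end{thm}

\begin{rmk}
The quantity $N$ is invariant under $w_0\mapsto w_0(\lambda\,\cdot)$. The exponent $3$ cannot be lowered: the data in Theorem \ref{thm:blowup} have compactly supported $q_0\in L^p$ for all $p<2/(1-\alpha)$.
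\end{rmk}

Finally, the growth bound of \cite{EL} does not need the moment condition in \eqref{eq:CJLglob}.

\begin{prop}\label{prop:growth}
In Theorem \ref{thm:global} or \ref{thm:yud}, suppose that $u_0\in L^2$ and $(1+r+s)q_0\in L^\infty$. Then $\nrm{w(t)}_{L^\infty}\le C(1+t)^4$, with $C$ depending on $u_0$.
\end{prop}

We do not claim that these growth rates are attained, and we do not treat dimensions above four.

\subsection{Key ideas}

\noindent\textbf{Separating the origin from the axes.} We prove that $|u(x)|\lesssim|x|\,\nrm{q}_{L^{2,1}}$. The norm on the right is conserved, and it is finite for all admissible data in $C^{1,\beta}\cap L^2$. So in finite time the distance of a particle from the origin changes by a bounded factor. At a given distance from the origin, the flow near an axis resembles an axisymmetric flow in $\bbR^3$, and the stretching rate is controlled by an $L^{3,1}$ norm. At $\alpha=\frac13$ this norm diverges, but the resulting loss is only logarithmic in the accumulated stretching.

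\medskip
\noindent\textbf{Prescribing the vorticity on a cone.} The singularity forms at a moving point of the axis $\{r=0\}$, that is, on a circle in $\bbR^4$. Let $y=(r,z)$ be coordinates centered at this point. Vorticity of size $|y|^{-\eps}$ generates a hyperbolic flow of strength $|y|^{-\eps}/\eps$, which dominates the rest of the velocity. This flow carries particles from the vicinity of the axis across the cone $\{z=r\}$, and it almost conserves $r^2z$. A particle with $q=r^{-1-\eps}$ on the cone therefore started with $w\approx r\,(r^2z)^{-1/3}$. This is the origin of the exponent $\frac13$.

The errors in this picture have relative size $\eps$, but they accumulate to powers of $T-t$, so they cannot be neglected. For this reason we do not prescribe the initial data. We assign to each particle its value of $q$ \emph{when it crosses the cone}, and find the solution by Schauder's theorem. The accumulated errors then only lower the H\"older exponent of the resulting data by $O(\sqrt\eps)$.

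\subsection{Literature review}

\subsubsection{Global regularity of axisymmetric flows}

For swirl-free flows in $\bbR^3$, global existence goes back to Ukhovskii--Yudovich \cite{UY}. Danchin \cite{Dan} reached the critical condition $\omega/r\in L^{3,1}$, and Theorem \ref{thm:yud} is the bi-rotational counterpart of his theorem. Shao--Wei--Zhang \cite{SWZ} treated $L^{3,\infty}$, which includes compactly supported $C^{1/3}$ vorticity. For axisymmetric flows in $\bbR^4$, Miller \cite{Mil} used the conserved norm $\nrm{\omega/r^2}_{L^{2,1}}$. Our bound for $|u|/|x|$ is an analogue of that idea, although here it does not control the stretching. The use of energy in Proposition \ref{prop:growth} follows Lim--Jeong \cite{LJ}.

\subsubsection{Singularity formation for H\"older data}

Elgindi \cite{Elg} proved blow-up of swirl-free axisymmetric $C^{1,\alpha}$ flows in $\bbR^3$ for small $\alpha$; see also \cite{EGM}. C\'ordoba--Mart\'inez-Zoroa--Zheng \cite{CMZ} gave a multiscale construction in which the data are found by backward evolution. The full range $\alpha<\frac13$ was reached by Shkoller \cite{Shk}, Chen \cite{Chen}, Shao--Wei--Zhang--Zhang \cite{SWZZ} and Bang--Cheskidov \cite{BC}. In Chen's profiles the spatial scaling exponent becomes large as $\alpha\to\frac13$, as it does in our construction.

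To our knowledge, all of these works use vorticity that is odd in the axial variable. The bi-rotational equations have no such reflection symmetry about a point $(0,s)$ with $s>0$, and we do not use these results. Lemma \ref{lem:strain} below is a version of the velocity expansions of Kiselev--\v Sver\'ak \cite{KS} and Elgindi \cite{Elg}.

\subsubsection{Bi-rotational flows in higher dimensions}

The global result of \cite{EL} holds in dimensions $4\le d\le6$, for bounded and decaying relative vorticity. Jeong--Lim \cite{JL} proved unbounded support growth for patches. For $d\ge5$, Yang \cite{Yang} constructed $C^1$ flows with $O(d-2)\times O(2)$ symmetry that blow up at the origin. His mechanism needs the two factors to have different dimensions, so it is not available in $\bbR^4$.

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects standard facts and the bounds on the Biot--Savart kernel. Theorems \ref{thm:global} and \ref{thm:yud} and Proposition \ref{prop:growth} are proved in Section \ref{sec:global}, and Theorem \ref{thm:blowup} in Section \ref{sec:blowup}. The Appendix verifies \eqref{eq:third} for Sobolev data.

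\section{Preliminaries}\label{sec:prelim}

\subsection{Lorentz spaces and classical solutions}

For functions of $(r,s)$, Lorentz norms on $\bbR^4$ and on $(\Pi,\mu)$ agree up to constants. For exponents in $(1,\infty)$, the space $L^{p,1}$ is normable, and \cite[Section 1.4]{Gra}
\[
\int|fg|\,d\mu\lesssim\nrm f_{L^{p,1}}\nrm g_{L^{p',\infty}},\qquad
\nrm{fg}_{L^{p,1}}\lesssim\nrm f_{L^{p_1,1}}\nrm g_{L^{p_2,\infty}},\qquad
\nrm{f\one_E}_{L^{p,1}}\lesssim\mu(E)^{1/p}\sup_E|f| ,
\]
where $1/p=1/p_1+1/p_2$.

We use the standard local theory \cite{BCD,BKM,Che,KP}. A divergence-free $u_0\in C^{1,\beta}\cap L^2$, $0<\beta<1$, generates a unique maximal \emph{classical solution} $u\in L^\infty_{loc}([0,T^*);C^{1,\beta})\cap C([0,T^*);L^2)$, and its energy is conserved. If $T^*<\infty$, then $\int_0^{T^*}\nrm{\omega}_{L^\infty}dt=\infty$. Regularity in $H^k$, $k>3$, persists on $[0,T^*)$. Admissible data give admissible solutions, and $q(t,X(t,a))=q_0(a)$.

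\subsection{Yudovich-type solutions}\label{subsec:yud}

A \emph{Yudovich-type solution} on $[0,T)$ is a divergence-free field such that
\[
u,\ \omega\in L^\infty_{loc}([0,T);L^\infty),\qquad \nb u\in L^\infty_{loc}([0,T);L^4),\qquad u(t)=u_0-\int_0^t\bbP(u\cdot\nb u)\,dt',
\]
where $\bbP$ is the Leray projection. No symmetry is required. Such a field is log-Lipschitz, so it has a unique volume-preserving flow.

\begin{lem}\label{lem:unique}
Two Yudovich-type solutions with the same initial data coincide.
\end{lem}

\begin{proof}
This is Yudovich's argument \cite{Yud}, carried out in $L^4$. The difference $v=u_1-u_2$ is Lipschitz in time with values in $L^4$. Since $u_1\cdot\nb v$ and $v\cdot\nb u_1$ have the same divergence,
\[
\rd_tv+u_1\cdot\nb v=-\bbP(v\cdot\nb u_2)+(I-\bbP)(v\cdot\nb u_1).
\]
On a compact time interval, $v$ is bounded and $\nrm{\nb u_i}_{L^p}\le Cp$ for $p\ge4$. Hence $\frac d{dt}\nrm v_{L^4}\le Cp\nrm v_{L^4}^{1-4/p}$, and $\nrm{v(t)}_{L^4}\le(4Ct)^{p/4}$. Let $p\to\infty$ for $t<1/(4C)$, and iterate.
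\end{proof}

\subsection{The Biot--Savart kernel}

For $\bar x=(\bar r,\bar s)\in\Pi$, let $\mathbb T_{\bar x}\subset\bbR^4$ be the corresponding torus. The Biot--Savart law $u_j=\sum_i\rd_i\Delta^{-1}\omega_{ij}$ reads $u(\bx)=\int_\Pi K(\bx,\bar x)w(\bar x)\,d\bar x$, where
\[
K(\bx,\bar x)=\frac1{2\pi^2}\int_{\mathbb T_{\bar x}}\frac{((\bx-\bar\bx)\cdot\bar e^r)\,\bar e^s-((\bx-\bar\bx)\cdot\bar e^s)\,\bar e^r}{|\bx-\bar\bx|^4}\,dS(\bar\bx).
\]
Away from $\mathbb T_{\bar x}$, the field $K(\cdot,\bar x)$ is smooth and admissible. We identify $x=(r,s)$ with $(r,0,s,0)$, write $K=(K^r,K^s)$, and set $\delta:=|x-\bar x|$.

\begin{lem}\label{lem:kernel}
We have
\begin{equation}\label{eq:K}
|\nb_x^jK(x,\bar x)|\lesssim\delta^{-1-j}\quad(j=0,1,2),\qquad |K^r(x,\bar x)|\lesssim\frac r{\delta(r+\delta)} .
\end{equation}
If $x=(0,s)$ with $\frac12\le s\le2$, and $\bar x=(\bar r,s+\bar z)$ with $\delta\le\frac14$, then
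\begin{equation}\label{eq:Kaxis}
\nb_xK(x,\bar x)=\frac34\,\frac{\bar r^2\bar z}{\delta^5}\,S+O(\delta^{-1}),\qquad S:=\operatorname{diag}(1,-2).
\end{equation}
\end{lem}

\begin{proof}
The torus $\mathbb T_{\bar x}$ is at distance $\delta$ from $x$, and it meets every ball of radius $R$ in area $O(R^2)$. This gives the first bound. The second follows from the case $j=0$ if $\delta\le2r$. If $\delta>2r$, it follows from the case $j=1$, because $K^r=0$ on $\{r=0\}$.

On this axis,
\[
K^s=-\frac1\pi\int_{-\pi}^\pi\frac{\bar r^2\bar s\cos\phi\,d\phi}{(\delta^2+4s\bar s\sin^2\frac\phi2)^2},\qquad
\rd_sK^s=\frac4\pi\int_{-\pi}^\pi\frac{\bar r^2\bar s\cos\phi\,(s-\bar s\cos\phi)\,d\phi}{(\delta^2+4s\bar s\sin^2\frac\phi2)^3}.
\]
The range $|\phi|\ge\pi/2$ contributes $O(1)$. On the rest, substitute $\xi=2\sqrt{s\bar s}\sin\frac\phi2$ to get
\[
\rd_sK^s=\frac{4\bar r^2}\pi\int_{\bbR}\frac{-\bar z+O(\delta^2+\xi^2)}{(\delta^2+\xi^2)^3}\,d\xi+O(1)=-\frac32\,\frac{\bar r^2\bar z}{\delta^5}+O(\delta^{-1}).
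\]
By symmetry $\rd_sK^r=\rd_rK^s=0$ on the axis, and incompressibility there reads $2\rd_rK^r+\rd_sK^s+K^s/s=0$. This proves \eqref{eq:Kaxis}.
\end{proof}

The orbit of $\bx$ contains $\gtrsim(1+r/R)(1+s/R)$ points at mutual distance at least $2R$. So if $|F|$ depends only on $(r,s)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:orbit}
R^{-4}\int_{|\bar\bx-\bx|<R}|F|\,d\bar\bx\lesssim\frac{\nrm F_{L^2(\bbR^4)}}{R\sqrt{(r+R)(s+R)}} .
\end{equation}

\section{Global regularity of $w$}\label{sec:global}

\subsection{Estimates of the velocity and the stretching rate}

Put $A:=\nrm{u^r/r}_{L^\infty}+\nrm{u^s/s}_{L^\infty}$. Every estimate for $u^r$ has a counterpart for $u^s$, obtained by exchanging $r$ and $s$.

The disc of radius $\delta$ about $x$ has $\mu$-measure at most $\pi\delta^2(r+\delta)(s+\delta)$. This is at most $\pi[\delta(|x|+\delta)]^2$, and for $\delta<|x|/2$ it is also $\lesssim|x|[\delta(r+\delta)]^{3/2}$. Therefore, as functions of $\bar x$,
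\begin{equation}\label{eq:weak}
\Big\|\frac1{\delta(|x|+\delta)}\Big\|_{L^{2,\infty}}\lesssim1,\qquad
\Big\|\frac{\one_{\{\delta<|x|/2\}}}{\delta(r+\delta)}\Big\|_{L^{3/2,\infty}}\lesssim|x|^{2/3}.
\end{equation}

\begin{lem}\label{lem:vel}
Let $u\in L^2$ be admissible with $w\in L^\infty$. For all $x\in\Pi$ and $R>0$,
\begin{align}
|u(x)|&\lesssim\frac{\nrm u_{L^2}}{R\sqrt{(r+R)(s+R)}}+\int_{\delta<R}\frac{|w|}\delta\,d\bar x,\label{eq:uloc}\\
\frac{|u^r(x)|}r&\lesssim\frac{\nrm u_{L^2}}{R^3}+\nrm q_{L^{2,1}}+\int_{\delta<\min\{R,|x|/2\}}\frac{|w|}{\delta(r+\delta)}\,d\bar x.\label{eq:Aloc}
\end{align}
Moreover,
\begin{equation}\label{eq:crit}
|u(x)|\lesssim|x|\,\nrm q_{L^{2,1}},\qquad A\lesssim\nrm q_{L^{2,1}}+\big\||x|^{2/3}q\big\|_{L^{3,1}}.
\end{equation}
\end{lem}

\begin{proof}
Split the kernel of $\nb\Delta^{-1}$ with a smooth radial cutoff that equals $1$ on $\{|\bx|\le R/2\}$ and vanishes on $\{|\bx|\ge R\}$. This writes $u=u_1+u_2$ with both parts equivariant. The kernel of the near part $u_1$ vanishes for $\delta\ge R$ and satisfies \eqref{eq:K}, by the same proof. Integrating by parts, $u_2=k*u$ with $|\nb^jk|\lesssim(R+|\bx|)^{-4-j}$. Summing \eqref{eq:orbit} over the radii $2^lR$, $l\ge0$, gives \eqref{eq:uloc}.

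Also $|u_2^r|/r\le\nrm{\nb u_2}_{L^\infty}\lesssim R^{-3}\nrm u_{L^2}$. Since $|w|\,d\bar x=|q|\,d\mu$, we get
\[
|u^r(x)|\lesssim \frac{r\nrm u_{L^2}}{R^3}+\int_{\delta<R}\frac{r}{\delta(r+\delta)}|q|\,d\mu .
\]
For $\delta\ge|x|/2$ we have $r+\delta\gtrsim|x|+\delta$, so \eqref{eq:weak} gives \eqref{eq:Aloc}. Now let $R\to\infty$ and use \eqref{eq:weak} again. The first bound in \eqref{eq:crit} follows because $r/(r+\delta)\le|x|/(|x|+\delta)$. The second follows from \eqref{eq:Aloc}, because $|\bar x|\simeq|x|$ when $\delta<|x|/2$.
\end{proof}

\subsection{Proof of global regularity for classical solutions}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $u_0\in C^{1,\beta}\cap L^2$ be admissible. The component $\omega_{13}=w\cos\theta\cos\phi$ is odd in $x_1$ and in $x_3$, so $|w_0|\lesssim\min\{\rho^\beta,1\}$. In particular \eqref{eq:third} holds if $\beta\ge\frac13$. For $H^k$ data it is Proposition \ref{prop:sob}. It remains to prove the general statement.

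Suppose that $T^*<\infty$. Constants below may depend on $u_0$, $\beta$ and $T^*$, but not on $t<T^*$. The label of a point $\bar x=X(t,a)$ is written $a=(r_0,s_0)$.

\medskip\noindent\textbf{Step 1: distance from the origin.} Let $|x|\ge1$ and $h\le1$. Mollifying at scale $h$ and using \eqref{eq:orbit}, we find $|\nb u_0(x)|\lesssim h^\beta+h^{-3}|x|^{-1/2}$. The choice $h=|x|^{-1/8}$ gives $|w_0|\lesssim|x|^{-\beta/8}$. Hence, on the rectangles $Q_{ij}=[2^i,2^{i+1})\times[2^j,2^{j+1})$,
\[
\nrm{q_0\one_{Q_{ij}}}_{L^{2,1}}\lesssim\sup_{Q_{ij}}|w_0|\lesssim2^{-\beta\max\{|i|,|j|\}/8},\qquad i,j\in\mathbb Z .
\]
So $q_0\in L^{2,1}$, and \eqref{eq:crit} yields
\begin{equation}\label{eq:dist}
|u(t,x)|\lesssim|x|,\qquad |X(t,a)|\simeq|a| .
\end{equation}

\noindent\textbf{Step 2: displacement.} As in \cite{CJL}, let $L(t):=1+\int_0^t\nrm u_{L^\infty}dt'$. We claim that $\nrm{u(t)}_{L^\infty}\lesssim L(t)$. For $|x|\le10L$ this follows from \eqref{eq:dist}. Let $|x|>10L$ and, say, $s\ge r$. We apply \eqref{eq:uloc} with $R=1$. Points with $\delta<1$ have labels with $|a-x|\le L$, so $s_0\simeq\bar s\simeq s$.

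If $r_0\ge1$, then $|w(t,\bar x)|=|w_0(a)|\,\bar r\bar s/(r_0s_0)\lesssim L$. These labels contribute $O(L)$ to the integral.

Labels with $r_0<1$ occur only if $r\le2L$, and then $\nrm{\delta^{-1}\one_{\{\delta<1\}}}_{L^{2,\infty}}\lesssim(Ls)^{1/2}$. For dyadic $h\le1$, the labels with $r_0\simeq h$ and $|a-x|\le L$ have measure $\lesssim h^2sL$, and $|q_0|\lesssim h^{\beta-1}/s$ on them. Their contribution is
\[
\lesssim(Ls)^{1/2}\cdot h^{\beta-1}s^{-1}\cdot(h^2sL)^{1/2}=h^\beta L .
\]
Summing over $h$ proves the claim. By Gr\"onwall's inequality, $L\lesssim1$.

\medskip\noindent\textbf{Step 3: stretching.} Let $\Lambda(t):=2\exp\int_0^tA\,dt'$. Then $|w(t,\bar x)|\le\Lambda|w_0(a)|$ and $r_0\le\Lambda\bar r$. We estimate the integral in \eqref{eq:Aloc} with $R=1$. Put $b=\min\{1,|x|\}$. By Steps 1 and 2, the labels involved satisfy $|a|\simeq|x|$ and $|a-x|\lesssim b$.

If $\rho(a)\ge1$, then $|w|\lesssim\min\{\bar r,1\}$ because $L\lesssim1$. If $\rho(a)\le\Lambda^{-4/\beta}$, then $|w|\lesssim\Lambda\rho(a)^\beta\le\Lambda^{-1}r_0^{\beta/2}$. In both cases $|w|\lesssim\bar r^{\beta/2}$, so these labels contribute
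\[
\lesssim\int_0^1(r+\delta)^{\beta/2-1}d\delta\lesssim1 .
\]
The remaining labels fall into $O(\log\Lambda)$ dyadic classes $\rho(a)\simeq h$. Each class has measure $\lesssim h^2|x|b$, and on it $|q_0|\lesssim(h/b)^{1/3}(h|x|)^{-1}$ by \eqref{eq:third}. By \eqref{eq:weak}, its contribution is
\[
\lesssim|x|^{2/3}\cdot(h/b)^{1/3}(h|x|)^{-1}\cdot(h^2|x|b)^{1/3}=1 .
\]
The same holds for $u^s/s$, so $\Lambda'/\Lambda=A\lesssim\log\Lambda$. Thus $\Lambda$ and $\nrm w_{L^\infty}$ are bounded on $[0,T^*)$. This contradicts the continuation criterion.
\end{proof}

\subsection{Proof of global regularity for Yudovich-type solutions}

\begin{proof}[Proof of Theorem \ref{thm:yud}]
First let $w_0\in C_c^\infty(\Pi)$, so that Theorem \ref{thm:global} gives a global solution. By \eqref{eq:crit}, $|X(t,a)|\le e^{CNt}|a|$, and then $A(t)\le CNe^{CNt}$. Hence
\begin{equation}\label{eq:ratio}
\Big|\log\frac{X^r(t,a)}{r_0}\Big|+\Big|\log\frac{X^s(t,a)}{s_0}\Big|\le e^{CNt}.
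\end{equation}
This bounds $w$ in $L^{4,1}\cap L^\infty$. It also bounds $u$, since $\nrm u_{L^\infty}\lesssim\nrm w_{L^{4,1}}$.

For general data, truncation and mollification give $w_0^n\in C_c^\infty(\Pi)$ with $\nrm{w_0^n}_{L^\infty}\le\nrm{w_0}_{L^\infty}$, converging to $w_0$ in $L^{4,1}$ and in the norm defining $N$. On bounded time intervals the solutions $u^n$ are uniformly bounded and uniformly log-Lipschitz, and $\nb u^n$, $\rd_tu^n$ are bounded in $L^4$. Along a subsequence $u^n\to u$ locally uniformly, and $u^n\cdot\nb u^n\rightharpoonup u\cdot\nb u$ in $L^4$. So $u$ is a global Yudovich-type solution, and it is unique by Lemma \ref{lem:unique}. The flows converge as well. Therefore \eqref{eq:ratio} and $q(t,X(t,a))=q_0(a)$ hold in the limit. They give the stated bound and propagate \eqref{eq:CJLloc}.

Finally, let $W=(1+r)(1+s)$. Then $|w_0|\le W|q_0|$, $W^{-1}\in L^4(\bbR^4)$, and $|x|^{2/3}W^{-1}\le W^{-1/3}\in L^{12}(\bbR^4)$. H\"older's inequality gives $\nrm{w_0}_{L^{4,1}}+N\lesssim\nrm{Wq_0}_{L^{4,1}}$.
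\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
We have $\nrm{u(t)}_{L^2}\le\nrm{u_0}_{L^2}$ in the Yudovich case too. Indeed $u\in L^4$ and $p\in L^2$ locally uniformly in time. So the local energy identity, with a cutoff $\chi_R$ at radius $R$, gives $\nrm{\chi_Ru(t)}_{L^2}\le\nrm{u_0}_{L^2}+C(t)/R$.

Since $(1+r)(1+s)q_0$ is bounded, $|w(t,\bar x)|\lesssim\min\{\bar r,L\}\min\{\bar s,L\}$. Put $G=\min\{r+R,L\}\min\{s+R,L\}$. Then \eqref{eq:uloc} gives $|u(t,x)|\lesssim R^{-1}G^{-1/2}+RG$. Choosing $R$ so that $R^4G^3=1$, we get $|u|\lesssim G^{1/4}\le L^{1/2}$. Hence $L\lesssim(1+t)^2$ and $\nrm w_{L^\infty}\lesssim L^2\lesssim(1+t)^4$.
\end{proof}

\section{Finite-time blow-up of $w$}\label{sec:blowup}

In this section $M$ is a large absolute constant, fixed in Lemma \ref{lem:invariant}, and $\eps>0$ is small depending on $M$ and $\alpha$. Implicit constants and the constants $C$ depend on neither $M$ nor $\eps$.

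\subsection{A convex set of vorticities}

Let $\bbH=\{y=(r,z):r>0\}$, and set
\[
T:=\eps^2,\qquad \ell(t):=(\eps(T-t))^{1/\eps},\qquad \Omega(t,y):=\max\{|y|,\ell(t)\}^{-\eps}.
\]
Note that $\ell'/\ell=-\ell^{-\eps}$ and $\ell(0)\ll\eps^2$. Let $B_j$ be the disc with center $(10\eps,10\eps)$ and radius $j\eps$.

Let $\calK$ be the set of nonnegative $f\in L^2((0,T)\times\bbH;dt\,dy)$ with the following properties for almost every $t$. In the outer region $|y|>\eps^2$,
\begin{enumerate}[label=(K\arabic*),leftmargin=3.5em]
\item $\eps^{-1}\one_{B_1}\le f\le M\eps^{-1}\one_{B_4}$.
\end{enumerate}
In the inner region $|y|\le\eps^2$,
\begin{enumerate}[label=(K\arabic*),leftmargin=3.5em,start=2]
\item $f\le\ell(t)^{-2}$, and $f=0$ unless $|y|\ge\ell(t)$ and $z\ge-\sqrt\eps\,r$;
\item $f\le M|y|^{-\eps}(r/|y|)^{1/4}$ if $r\le2z$;
\item $f\ge\frac14|y|^{-\eps}$ if $r\le z\le2r$ and $8\ell(t)\le|y|\le\eps^2/8$;
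\item $\int_{|y|\le R}f^{5/2}\,dy\le M^{5/2}R^{2-5\eps/2}$ for $0<R\le\eps^2$.
\end{enumerate}
The set $\calK$ contains the sum of the lower bounds in (K1) and (K4). It is convex, closed and bounded, so it is compact and metrizable in the weak topology.

Given $f\in\calK$, define
\[
U(t,c,y):=\int_\bbH K\big(y+(0,c),\,\bar y+(0,c)\big)f(t,\bar y)\,d\bar y,\qquad \tfrac12\le c\le2 .
\]
By \eqref{eq:K}, (K1), (K5) and H\"older's inequality, $|U|\lesssim M$. By (K2), $U(t,c,0)$ is Lipschitz in $c$, locally uniformly for $t<T$. So $\dot c=U^s(t,c,0)$, $c(0)=1$, has a unique solution, and $|c-1|\lesssim M\eps^2$.

Let $u$ be the Biot--Savart velocity of $w(t,r,s):=f(t,r,s-c(t))$. It is admissible and log-Lipschitz, locally uniformly for $t<T$. In the frame of the particle $(0,c(t))$ it becomes
\[
v(t,y):=U(t,c(t),y)-U(t,c(t),0).
\]
The flow $Y(t,a)$ of $v$ carries the measure $r_0(1+z_0)\,da$, where $a=(r_0,z_0)$, to $r(c(t)+z)\,dy$. Since $v$ is bounded, trajectories extend continuously to $t=T$.

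\subsection{Estimate of the velocity in the moving frame}

Define the strain
\[
\sigma(t,y):=\frac34\int_{|\bar y|\ge4|y|}\frac{\bar r^2\bar z}{|\bar y|^5}f(t,\bar y)\,d\bar y .
\]

\begin{lem}\label{lem:strain}
Let $f\in\calK$. For almost every $t$ and all $y\in\bbH$ with $|y|\le\eps^2$, writing $\sigma=\sigma(t,y)$ and $\Omega=\Omega(t,y)$, we have
\begin{equation}\label{eq:sigma}
\Omega/\eps\lesssim\sigma\lesssim M\Omega/\eps,\qquad |v(y)-\sigma Sy|\lesssim M\Omega|y| .
\end{equation}
If moreover $r\le z$, $y'\in\overline\bbH$ and $0<h:=|y-y'|\le r$, then
\begin{equation}\label{eq:lip}
|v(y)-v(y')-\sigma S(y-y')|\lesssim M\Omega h\Big(1+\Big(\frac r{|y|}\Big)^{1/4}\log\frac rh\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $f_{in}=f\one_{\{|\bar y|\le\eps^2\}}$. By (K2) and (K5), for all $R>0$,
\begin{equation}\label{eq:mass}
\int_{|\bar y|\le R}f_{in}\,d\bar y\lesssim MR^{2-\eps}\one_{\{R\ge\ell\}} .
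\end{equation}
Summing over dyadic annuli gives $\int_{|\bar y|\ge4|y|}|\bar y|^{-2}f_{in}\,d\bar y\lesssim M\Omega/\eps$. Together with (K1) and $\Omega\ge1$, this is the upper bound for $\sigma$. By (K2) it also shows that the region $\bar z<0$ contributes only $O(M\sqrt\eps)\,\Omega/\eps$. By (K1) and (K4), with $R_0=8\max\{|y|,\ell\}$, the region $\bar z>0$ contributes
\[
\gtrsim\frac1\eps+\frac1\eps\big(R_0^{-\eps}-(\eps^2/8)^{-\eps}\big)_+\ge\frac{1+(\Omega/2-2)_+}\eps\gtrsim\frac\Omega\eps .
\]
This proves the lower bound.

Write $U=U_1+U_2$, where $U_1$ is generated by $f_1=f\one_{\{|\bar y|<4|y|\}}$. On the half-disc of radius $2|y|$, the bounds \eqref{eq:K}, \eqref{eq:mass} and (K1) give
\[
|\nb^2U_2|\lesssim M\Omega/|y|+M\eps^{-2}\lesssim M\Omega/|y| .
\]
By \eqref{eq:Kaxis}, $\nb U_2(0)=\sigma S+O(M)$. Hence $|\nb U_2-\sigma S|\lesssim M\Omega$ on that half-disc. By (K2), (K5) and H\"older's inequality,
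\[
\nrm{U_1}_{L^\infty}\lesssim|y|^{1/5}\nrm{f_1}_{L^{5/2}(d\bar y)}\lesssim M\Omega|y| .
\]
This proves \eqref{eq:sigma}, and also \eqref{eq:lip} when $h\ge|y|/8$.

Let $h<|y|/8$ and $\delta=|y-\bar y|$. Since $r\le z$, the points with $\delta\le|y|/4$ satisfy $\bar r\le2\bar z$. There, (K2) and (K3) give $f\lesssim M\Omega((r+\delta)/|y|)^{1/4}$. We use \eqref{eq:K} with $j=0$ for $\delta\le2h$ and with $j=1$ for $\delta\ge2h$, together with \eqref{eq:mass} for $\delta\ge|y|/4$. This gives
\[
|U_1(y)-U_1(y')|\lesssim M\Omega h\Big(1+\int_{2h}^{|y|/4}\Big(\frac{r+\delta}{|y|}\Big)^{1/4}\frac{d\delta}\delta\Big).
\]
Splitting the integral at $\delta=r$ proves \eqref{eq:lip}.
\end{proof}

We record the consequences for a trajectory $Y=(r,z)$. Its total displacement is $O(M\eps^2)$. In the inner region $|v|\lesssim M\eps$, so the displacement there is $O(M\eps^3)$. In particular, trajectories with $|a|\le\frac34\eps^2$ stay in the inner region. There, wherever $z\ge-r$,
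\begin{equation}\label{eq:traj}
\frac{\dot r}r=(1+O(M\eps))\,\sigma,\qquad
\frac d{dt}\frac zr=\sigma\Big[-3\,\frac zr+O(M\eps)\Big(1+\frac{|z|}r\Big)\Big].
\end{equation}
The first formula follows from \eqref{eq:sigma} if $|z|\le r$, and from \eqref{eq:lip} with $y'=(0,z)$ if $z\ge r$. The second then follows from \eqref{eq:sigma}.

Thus $z/r$ strictly decreases while $z/r\ge\sqrt\eps/2$, and it increases while $-1\le z/r\le-\sqrt\eps/2$. A trajectory with $z_0>0$ therefore stays in $\{z\ge-\sqrt\eps\,r\}$, and $r$ increases along it. For $z>0$ put
\[
\kappa:=r/z,\qquad \lambda:=(r^2z)^{1/3}=z\kappa^{2/3}.
\]
In the sector $r\le2z$, \eqref{eq:traj} gives
\begin{equation}\label{eq:sector}
\dot z/z\le-\sigma,\qquad \dot\kappa/\kappa\simeq\sigma,\qquad |\dot\lambda/\lambda|\lesssim M\eps\,\dot\kappa/\kappa .
\end{equation}

\subsection{The fixed point}

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty]$. The function
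\[
g(t,\lambda):=\lambda^{-1-\eps}\chi(\lambda/\ell(t))
\]
is continuous on $[0,T]\times(0,\infty)$. For a label with $|a|\le\frac34\eps^2$ and $z_0>0$, let $\tau(a)$ be the first time at which $z\le r$, with $\tau=T$ if there is no such time. By \eqref{eq:traj}, $z>r$ on $[0,\tau)$ and $z<r$ on $(\tau,T]$. Set
\[
\lambda_*(a):=\lambda(Y(\tau(a),a))>0,\qquad q_*(a):=g(\tau(a),\lambda_*(a)),
\]
and let $q_*=0$ for $z_0\le0$.

Fix smooth cutoffs $\eta_1,\eta_2$ with $\one_{\{|a|\le\eps^2/4\}}\le\eta_1\le\one_{\{|a|\le\eps^2/2\}}$ and $\one_{B_2}\le\eta_2\le\one_{B_3}$. We define a new vorticity $\tilde f$ by
\begin{equation}\label{eq:map}
\tilde f(t,y):=r\,(c(t)+z)\,\big[\eta_1(a)q_*(a)+\eps^{-2}\eta_2(a)\big],\qquad y=Y(t,a),
\end{equation}
extended by zero to $\bbH$. On its support, $\frac12\le c+z\le2$.

\begin{lem}\label{lem:invariant}
If $M$ is a sufficiently large absolute constant and $\eps$ is small, then $\tilde f$ satisfies {\rm(K1)--(K5)} for every $t\in[0,T)$.
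\end{lem}

\begin{proof}
Property (K1) follows from the displacement bounds, since $6\eps\le r\le14\eps$ on $B_4$. From now on we consider labels with $|a|\le\frac34\eps^2$.

\medskip\noindent\textbf{Step 1: the support.} Suppose $q_*(a)\ne0$, so that $z_0>0$ and $\lambda_*>\ell(\tau)$. We know that $z\ge-\sqrt\eps\,r$. For $\tau\le t<T$,
\begin{equation}\label{eq:after}
r(t)\ge r(\tau)\ge\lambda_*>\ell(\tau)\ge\ell(t).
\end{equation}
If $\tau>0$, then $z(\tau)\ge\lambda_*>\ell(\tau)$. Before time $\tau$, the ratio $z/\ell$ decreases whenever $z\le2\ell$. Indeed, in that case $-\dot z/z\ge\sigma\gtrsim\ell^{-\eps}/\eps$, while $-\ell'/\ell=\ell^{-\eps}$. So $z\le\ell$ at an earlier time would force $z(\tau)\le\ell(\tau)$. Hence $|Y(t,a)|>\ell(t)$ for all $t<T$.

\medskip\noindent\textbf{Step 2: pointwise bounds.} Suppose that $r\le2z$ at time $t$. By \eqref{eq:traj}, the same holds at all earlier times. Between the times $t$ and $\tau$, the slope $\kappa$ is monotone and lies between $\kappa(t)$ and $1$. Integrating \eqref{eq:sector}, we obtain at time $t$
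\begin{equation}\label{eq:needle}
\lambda_*=\lambda\,\kappa^{O(M\eps)},\qquad r\lambda_*^{-1-\eps}=z^{-\eps}\kappa^{1/3+O(M\eps)} .
\end{equation}
Thus $\tilde f\le C|y|^{-\eps}(r/|y|)^{1/4}$ in this sector, which gives (K3) for $M\ge C$. The bound $\tilde f\le\ell^{-2}$ follows from this and Step 1 when $t<\tau$, and from \eqref{eq:after} when $t\ge\tau$. So (K2) holds.

A point in the region of (K4) has $\frac12\le\kappa\le1$, and its label satisfies $\eta_1(a)=1$ and $\tau\ge t$. Also $\lambda\ge0.56|y|$ there, so $\lambda_*\ge|y|/2\ge2\ell(\tau)$ and $q_*=\lambda_*^{-1-\eps}$. Now \eqref{eq:needle} gives (K4).

\medskip\noindent\textbf{Step 3: the integral bound.} By Step 2, the particles with $t<\tau$ contribute $O(R^{2-5\eps/2})$ to (K5). For the others, take powers of two $m\le R$, and let
\[
E:=\{a:\ q_*(a)\ne0,\ \ \tau\le t,\ \ m\le\lambda_*<2m,\ \ R\le r(t)<2R\}.
\]
By \eqref{eq:after}, these sets cover all remaining particles that carry vorticity. The flow preserves $d\nu=r\,dy$ up to a factor of $4$. We claim that
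\begin{equation}\label{eq:volume}
\nu(E)\lesssim Mm^3(R/m)^\eps\log(2R/m).
\end{equation}
Since $Y(t,E)\subset\{|y|\le3R\}$, we may assume $m\le R/8$. The labels with $\tau=0$ satisfy $r_0<2R$ and $0<z_0\le\min\{r_0,8m^3/r_0^2\}$. They have measure $\lesssim m^3\log(2R/m)$.

Let $E'$ be the rest of $E$. For $a\in E'$ we have $r(\tau)=\lambda_*$. By \eqref{eq:sigma}, \eqref{eq:traj} and \eqref{eq:after},
\[
R^{-\eps}/\eps\lesssim\dot r/r\lesssim Mm^{-\eps}/\eps\qquad\text{on }[\tau,t].
\]
The lower bound gives $t-\tau\le J:=C\eps R^\eps\log(2R/m)$. The upper bound shows that $r$ needs a time $\gtrsim\eps m^\eps/M$ to go from $2m$ to $4m$, and during that time $|Y|\le6m$. By Fubini's theorem,
\[
\frac{\eps m^\eps}M\,\nu(E')\lesssim\int_{(t-J)_+}^t\nu\{a:|Y(t',a)|\le6m\}\,dt'\lesssim Jm^3 .
\]
This proves \eqref{eq:volume}. Since $\tilde f\lesssim Rm^{-1-\eps}$ on $Y(t,E)$,
\[
\int_{Y(t,E)}\tilde f^{5/2}dy\lesssim(Rm^{-1-\eps})^{5/2}\,\frac{\nu(E)}R\lesssim MR^{2-5\eps/2}\Big(\frac mR\Big)^{(1-7\eps)/2}\log\frac{2R}m .
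\]
Summing over $m$, and then over dyadic radii, gives $\int_{|y|\le R}\tilde f^{5/2}dy\le CMR^{2-5\eps/2}$ for all $R\le\eps^2$. This is (K5) once $M^{3/2}\ge C$.
\end{proof}

\begin{lem}\label{lem:fixed}
There is $f\in\calK$ with $\tilde f=f$.
\end{lem}

\begin{proof}
By the Schauder--Tychonoff theorem, it suffices to show that $f_n\rightharpoonup f$ in $\calK$ implies $\tilde f_n\rightharpoonup\tilde f$. Fix a label $a$. The curves $c_n$ and $Y_n(\cdot,a)$ are uniformly Lipschitz, so subsequences converge uniformly on $[0,T]$.

We can pass to the limit in the integral equations for these curves on $[0,t]$, for any $t<T$. Indeed, there the $f_n$ are uniformly bounded and supported in a fixed bounded set. On that set, the kernels evaluated along the curves converge in $L^1(dt'd\bar y)$, because they converge almost everywhere and are uniformly integrable by \eqref{eq:K}. The limiting equations have unique solutions. Hence $c_n\to c$ and $Y_n(\cdot,a)\to Y(\cdot,a)$ uniformly on $[0,T]$.

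The strict signs of $z-r$ before and after $\tau$ now give $\tau_n(a)\to\tau(a)$. Since $g$ is continuous, $\tilde f_n(0,\cdot)\to\tilde f(0,\cdot)$ pointwise, and these functions are uniformly bounded by Lemma \ref{lem:invariant}. For a continuous test function $\varphi$,
\[
\iint\varphi\,\tilde f_n\,dy\,dt=\iint\varphi(t,Y_n(t,a))\,\tilde f_n(0,a)\,da\,dt .
\]
Dominated convergence finishes the proof.
\end{proof}

\subsection{H\"older regularity of the initial data}

\begin{lem}\label{lem:holder}
Let $\alpha<\frac13$. If $\eps$ is small enough, then $\tilde f(0,\cdot)\in C^\alpha(\overline\bbH)$, and it vanishes on $\{r=0\}$.
\end{lem}

\begin{proof}
It suffices to treat $F(a)=r_0q_*(a)$ for $|a|\le\frac34\eps^2$. On $\{z_0\le r_0\}$ it is the restriction of a smooth function, since it equals $r_0\,g(0,\lambda(a))$ for $z_0>0$ and vanishes for $r_0^2z_0\le\ell(0)^3$. So we consider the sector $r_0\le z_0$.

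By Step 1 of Lemma \ref{lem:invariant}, $F=0$ for $|a|\le\ell(0)$. By \eqref{eq:needle}, with $\alpha':=\frac13-CM\eps$,
\begin{equation}\label{eq:size}
F(a)\le r_0\lambda_*^{-1-\eps}\le C_\eps r_0^{\alpha'}\qquad\text{if }z_0\ge\ell(0)/4 .
\end{equation}
In particular $F\le C_\eps r_0^{\alpha'}$ in the whole sector. Choose $\eps$ so that $\alpha'\ge(1+\sqrt\eps)\alpha$.

Let $a\ne a'$ lie in the sector, with $r_0'\le r_0$, and put $h_0=|a-a'|$. If $h_0\ge\eps r_0^{1+\sqrt\eps}$, the size bound already gives $|F(a)-F(a')|\le C_\eps h_0^\alpha$. Assume that $h_0<\eps r_0^{1+\sqrt\eps}$. We may also assume $z_0\ge\ell(0)/4$, since otherwise both values vanish.

Let $\tau_1\le\tau_2$ be the times $\tau(a),\tau(a')$ in increasing order. Let $h(t)$ be the distance between the two trajectories, and $P=\log(r/h)$, where $r$ and $\kappa$ refer to the trajectory of $a$. The largest eigenvalue of $S$ is $1$. So on $[0,\tau_1)$, as long as $P\ge0$, the estimates \eqref{eq:lip}, \eqref{eq:traj} and \eqref{eq:sector} give
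\[
\dot P\ge-b\,(1+\kappa^{1/4}P)\,\dot\kappa/\kappa,\qquad b:=CM\eps .
\]
Multiply by $\exp(4b\kappa^{1/4})$ and integrate. Since $r_0\le\kappa\le1$ and $P(0)\ge\sqrt\eps\log(1/r_0)$,
\[
P(t)\ge e^{-4b}P(0)-b\log(1/r_0)\ge\tfrac12P(0).
\]
Hence $h\le\gamma r$ on $[0,\tau_1]$, where $\gamma:=(h_0/r_0)^{1/2}\le\sqrt\eps$.

At time $\tau_1$ we have $r\le z$. So the values of $\log\lambda$ and $\log\kappa$ for the two particles differ by $O(\gamma)$. If $\tau_1<\tau_2$, one particle has $\kappa=1$ at time $\tau_1$. The other then has $|\log\kappa|\lesssim\gamma$ on $[\tau_1,\tau_2]$, and \eqref{eq:sector} gives $\int_{\tau_1}^{\tau_2}\sigma\,dt\lesssim\gamma$ and $|Y|\simeq\lambda_*(a)$ along it. Since $\Omega\lesssim\sigma$, in all cases
\[
\lambda_*(a')=(1+O(\gamma))\lambda_*(a),\qquad \int_{\tau_1}^{\tau_2}\max\{\lambda_*(a),\ell(t)\}^{-\eps}dt\lesssim\gamma .
\]
Now $|\rd_\lambda g|\lesssim\lambda^{-2-\eps}$ and $|\rd_tg|\lesssim\lambda^{-1-\eps}\max\{\lambda,\ell\}^{-\eps}$. Together with \eqref{eq:size}, this gives
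\[
|F(a)-F(a')|\lesssim\gamma\,r_0\lambda_*(a)^{-1-\eps}\le C_\eps(h_0/r_0)^{1/2}r_0^\alpha\le C_\eps h_0^\alpha. \qedhere
\]
\end{proof}

\subsection{Proof of blow-up}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Let $f$ be the fixed point, represented for every $t<T$ by \eqref{eq:map}, and let $w,u$ be the associated vorticity and velocity. Then $w\ge0$ is supported near $(r,s)=(0,1)$, and it is bounded locally uniformly for $t<T$. By Lemma \ref{lem:holder}, $w_0\in C^\alpha$ and $|w_0|\le C_\eps r^\alpha$. Since $|\nb e^r|\le1/r$, it follows that $\omega_0\in C_c^\alpha(\bbR^4)$. Hence $u_0\in C^{1,\alpha}\cap L^2$.

By \eqref{eq:map}, the measure $w\,dx$ is transported by the flow of $u$. That is, $\rd_tw+\rd_r(u^rw)+\rd_s(u^sw)=0$ weakly in $\Pi$. In terms of the one-form $\iota_u\omega=w(u^rds-u^sdr)$, this says that $\rd_t\omega+d\,\iota_u\omega=0$ away from the plane $\{r=0\}$. Both forms are bounded and the plane has codimension two, so a cutoff argument extends the equation to $\bbR^4$.

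Consequently $u(t)-u_0+\int_0^t\bbP(\iota_u\omega)\,dt'$ is an $L^2$ field with zero curl and divergence, and so it vanishes. As $\iota_u\omega=u\cdot\nb u-\frac12\nb|u|^2$, the field $u$ is a Yudovich-type solution on $[0,T)$.

The classical solution with data $u_0$ has compactly supported vorticity, so it is also of Yudovich type. By Lemma \ref{lem:unique} it equals $u$ as long as both are defined, and the continuation criterion gives $T^*\ge T$. Finally, by (K4),
\[
\nrm{w(t)}_{L^\infty}\ge\tfrac14(8\ell(t))^{-\eps}\ge\frac1{8\eps(T-t)}\ge\frac1{T-t} .
\]
Therefore $T^*=T$.
\end{proof}

\appendix

\section{Vorticity near the axes for Sobolev data}

\begin{prop}\label{prop:sob}
If $u_0\in H^k(\bbR^4)$, $k>3$, is admissible, then $u_0\in C^{1,\beta}$ for some $\beta\in(0,1)$, and $|w_0(x)|\lesssim(\rho(x)/|x|)^{1/2}$. In particular, \eqref{eq:third} holds.
\end{prop}

\begin{proof}
We may assume $k=3+\beta$ with $0<\beta<1$, so the first claim is the Sobolev embedding. Let $\omega_0=\sum_{j\ge0}\omega^{(j)}$ be an inhomogeneous Littlewood--Paley decomposition with radial multipliers. Each $\omega^{(j)}$ is the vorticity of a smooth admissible field, so it vanishes on $\{rs=0\}$. Also $\nrm{\omega^{(j)}}_{L^2}\lesssim2^{-j(2+\beta)}$, and $\omega^{(j)}=2^{4j}\varphi(2^j\cdot)*\omega^{(j)}$ for a fixed Schwartz function $\varphi$. Summing \eqref{eq:orbit} over the radii $2^{l-j}$, $l\ge0$, gives
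\[
|\nb^i\omega^{(j)}(\bx)|\lesssim2^{j(i-\beta)}(1+2^j|x|)^{-1/2},\qquad i=0,1 .
\]
The segment from $\bx$ to the nearest point of $\{rs=0\}$ stays at distance at least $|x|/\sqrt2$ from the origin. Hence
\[
|\omega^{(j)}(\bx)|\lesssim2^{-j\beta}(1+2^j|x|)^{-1/2}\min\{1,2^j\rho(x)\}\le2^{-j\beta}(\rho(x)/|x|)^{1/2},
\]
and it remains to sum over $j$.
\end{proof}

\end{document}
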